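\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{maincorollary}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dm}{\diff^1_m(M)}

\begin{document}

\title[Smooth models of generic diffeomorphisms]{Smooth models of $C^1$ generic diffeomorphisms in dimension three}
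\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^1$ generic volume preserving diffeomorphism of a closed three-manifold is topologically conjugate to a $C^\infty$ diffeomorphism if and only if it is Anosov. In the dissipative setting, a generic diffeomorphism approximated by heterodimensional cycles is conjugate to no $C^\infty$ diffeomorphism. The obstruction is present even for partially hyperbolic systems, which have principal symbolic extensions. It comes from the linking of strong stable and strong unstable curves.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Results}

A $C^1$ diffeomorphism $f$ of a closed connected manifold $M$ has a {\it smooth model} if there are a $C^\infty$ diffeomorphism $g$ and a homeomorphism $h$ of $M$ with $h\circ f=g\circ h$. Nothing else is asked of $g$. It may be far from $f$, its periodic points may be degenerate, and it need not preserve a volume or a dominated splitting.

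Much of our knowledge of non hyperbolic dynamics concerns $C^1$ generic diffeomorphisms. It is thus a basic question whether their topological dynamics occurs among smooth systems at all. Structurally stable diffeomorphisms clearly have smooth models. The examples of Denjoy on the circle and of Harrison \cite{H1,H2} in higher dimensions do not, but they are very special.

A generic obstruction comes from entropy. A {\it symbolic extension} of $f$ is a subshift on finitely many symbols having $f$ as a factor. It is {\it principal} if the factor map preserves the entropy of every invariant measure. By Buzzi \cite{Bz} and Boyle, Fiebig and Fiebig \cite{BFF}, a diffeomorphism with a smooth model has a principal symbolic extension. A model of class $C^{1+\alpha}$ already gives a symbolic extension, by Burguet \cite{Bu} on surfaces, Burguet and Liao \cite{BL} in dimension three, and a recent preprint of Luo and Yang \cite{LY} in general. On the other hand, Downarowicz and Newhouse \cite{DN} showed that a generic area preserving surface diffeomorphism is Anosov or has no symbolic extension. Their method, which rests on homoclinic tangencies, was carried further in \cite{As,DF,CT,BCF}.

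Let $\dm$ be the space of $C^1$ diffeomorphisms preserving a smooth volume $m$. In dimension at least three, Catalan \cite{Cat} proved that a generic $f\in\dm$ has a symbolic extension exactly when it is {\it partially hyperbolic}. Here this means that $TM$ has a dominated splitting into a contracted bundle, one-dimensional center bundles and an expanded bundle. He deduced that a generic $f$ with a smooth model is partially hyperbolic. Symbolic extensions can say no more, since partially hyperbolic diffeomorphisms are $h$-expansive and have principal symbolic extensions \cite{DFPV,LVY}. As far as we know, no obstruction to a smooth model was available for generic diffeomorphisms in this class.

We give the complete answer in dimension three.

\begin{mainthm}\label{thmA}
Let $\dim M=3$. There is a residual subset $\mathcal R\subset\dm$ such that $f\in\mathcal R$ has a smooth model if and only if $f$ is Anosov.
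\end{mainthm}

Together with \cite{Cat} and \cite{DFPV}, this gives a trichotomy.

\begin{maincorollary}
If $\dim M=3$, a generic $f\in\dm$ satisfies exactly one of the following:
\begin{itemize}
\item[1-] it is Anosov, and has a smooth model;
\item[2-] it is partially hyperbolic, and has a principal symbolic extension but no smooth model;
\item[3-] it is not partially hyperbolic, and has no symbolic extension.
\end{itemize}
\end{maincorollary}

The second case holds, for instance, for generic conservative perturbations of the product of an Anosov automorphism of $\mathbb T^2$ by the identity of the circle.

The volume plays no role in the obstruction. Recall that a {\it heterodimensional cycle} is a pair of hyperbolic periodic orbits with different stable dimensions, such that the unstable manifold of each meets the stable manifold of the other.

\begin{mainthm}\label{thmC}
Let $\dim M=3$. There is a residual subset $\mathcal R\subset\diff^1(M)$ such that no $f\in\mathcal R$ which is a limit of diffeomorphisms with heterodimensional cycles has a smooth model.
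\end{mainthm}

A diffeomorphism is {\it tame} if it robustly has finitely many chain recurrence classes. Bonatti and D\'iaz \cite{BD1} proved that tame diffeomorphisms are approximated by hyperbolic ones (Axiom A without cycles) or by ones with heterodimensional cycles. Hence we obtain:

\begin{maincorollary}
In dimension three, a generic tame diffeomorphism with a smooth model is hyperbolic. A generic robustly transitive diffeomorphism has a smooth model if and only if it is Anosov.
\end{maincorollary}

\begin{remark}
For surfaces, the analogue of Theorem \ref{thmA} follows from \cite{DN}. Our proof uses that strong leaves are curves, and it uses a number of derivatives of the model which depends on its Lipschitz constant. It does not decide the partially hyperbolic case in higher dimensions, or for models of a fixed finite class $C^r$.
\end{remark}

Both theorems follow from a local statement.

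\begin{mainprop}\label{mainprop}
Let $\dim M=3$. Suppose that $f\in\diff^1(M)$ has a heterodimensional cycle (resp. that $f\in\dm$ is not Anosov). Then every neighborhood of $f$ in $\diff^1(M)$ (resp. $\dm$) contains a non empty open set in which the diffeomorphisms with a smooth model form a meager subset.
\end{mainprop}

The idea is to create, over a fixed horseshoe of definite entropy, a stack of $N$ horseshoes which are alternately attracting and repelling in the center direction. In a smooth model most of their strong leaves have bounded geometry, uniformly in $N$. So many of them nearly coincide. Two nearly coincident strong stable curves bound a thin ribbon, and the strong unstable curves linked with them must pass through it. This traps whole horseshoes inside Lyapunov charts, and forces the model to be partially hyperbolic there. Its strong holonomies are then almost affine at small scales, which is incompatible with a pattern placed between the horseshoes beforehand.

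Several ingredients come from earlier work. The steering of orbits in Section 2 is in the spirit of \cite{BBD}, and affine horseshoes with large entropy were built in \cite{ACW}. Lemma \ref{reparam} is a form of Yomdin's estimate \cite{Y} with the control of distortion introduced by Burguet \cite{Bu}. The use of forced crossings of invariant curves was suggested by the work of Buzzi, Crovisier and Sarig on surfaces \cite{BCS}. Returns to Lyapunov charts are used as in Katok's construction of horseshoes \cite{KM}. The last contradiction is a distortion argument of a kind familiar for groups acting on the interval \cite{N}.

In Section 2 we build horseshoes with neutral center and definite entropy, and in Section 3 we perturb them into stacks. Section 4 studies the strong leaves of a stack in a smooth model. In Section 5 we obtain the obstruction, and prove Proposition \ref{mainprop} and Theorems \ref{thmA} and \ref{thmC}.

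\section{Flat horseshoes and some perturbation results}

From now on $\dim M=3$. We treat both settings at once. In the conservative one all perturbations preserve $m$, and charts send $m$ to a constant multiple of Lebesgue measure. The main result of this section is Proposition \ref{flat}.

Smooth diffeomorphisms are dense in both settings \cite{Av}. We also use two local perturbations. They follow, after rescaling to the unit ball, from cut-off functions or from the pasting lemma \cite{AM}.
\begin{itemize}
\item[(P1)] A translation by a small vector $v$ on $B(z,\rho/2)$ extends to a smooth volume preserving diffeomorphism supported in $B(z,\rho)$, at $C^1$ distance $O(|v|/\rho)$ from the identity.
\item[(P2)] If $F$ is smooth and $A$ is linear, then $F$ can be smoothly modified in $B(z,\rho)$ so as to equal $z'\mapsto F(z)+A(z'-z)$ on $B(z,\rho/2)$. The $C^1$ size of the modification tends to zero with $\rho+\|A-DF(z)\|$, uniformly under bounds on the derivatives of $F$ in the ball. Volume is preserved if $F$ and $A$ preserve it.
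\end{itemize}

\begin{definition}
A {\it flat box} of $f$ is given by a chart with coordinates $(x,t,y)$ containing $[-1,1]^3$, an integer $n_0$, and two families $(X_e)$, $(Y_e)$, each of five disjoint compact intervals in $(-1,1)$, with the following property. Near each strip $H_e=[-1,1]^2\times Y_e$,
$$f^{n_0}(x,t,y)=(\lambda_ex+x_e,\;t,\;\mu_ey+y_e).$$
This map sends $H_e$ onto $X_e\times[-1,1]^2$, and $f^i(H_e)$ misses $[-1,1]^3$ for $0<i<n_0$.
\end{definition}

The next lemma is the usual first step in the construction of blenders.

\begin{lemma}\label{box}
Every $f$ as in Proposition \ref{mainprop} is a limit of diffeomorphisms with a flat box.
\end{lemma}

\begin{proof}
After a perturbation there is a periodic point with eigenvalues $\lambda,\pm1,\mu$, where $|\lambda|<1<|\mu|$, whose strong stable and strong unstable manifolds meet outside its orbit. For a cycle this is proved in \cite{BD1}. For a conservative non Anosov diffeomorphism it is proved in \cite[Section 2]{Cat}, using \cite{AC}; see also \cite{HHTU}. One then makes the dynamics affine and diagonal near the periodic orbit and along the transition. The center multiplier of the transition can be made $\pm1$ by spreading the correction along the infinite homoclinic orbit. This gives, for an iterate, an affine horseshoe with two branches $0,1$ whose center maps are $t\mapsto\pm t$; see \cite[Section 5]{BD2} and \cite[Section 2]{Cat}.

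Let $1$ be the branch containing the transition. Choose five words $10^a10^b10^c1$ with $a,b,c\ge1$ and $a+b+c=6$. Each letter occurs in them an even number of times, and $11$ occurs only where two words are joined. So they define first returns, preserving $t$, to the box of points whose previous and present letters are both $1$. Rescale this box.
\end{proof}

\subsection*{The open set $\cU$}
Fix a diffeomorphism with a flat box. Choose $L_0\geq2$ and $\chi_0>0$ such that $L_0^{-1}<|\lambda_e|<e^{-\chi_0}$ and $e^{\chi_0}<|\mu_e|<L_0$. Let $\kappa>0$ be small in terms of the box. Label the branches by $\cA=\{0\}\cup\{\pm\}^2$. By a perturbation of size $O(\kappa)$, which keeps them affine and diagonal, replace their center maps by
$$t\mapsto \exp(-\kappa^2)\,t\quad\text{for }e=0,\qquad t\mapsto \exp(e'\kappa)\,t+e''\kappa\quad\text{for }e=(e',e'').$$
The determinants are restored by changing $\lambda_e$. We call $e'$ the {\it sign} of the letter $(e',e'')$.

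Let $\cU$ be a small open neighborhood of the resulting diffeomorphism. For $f\in\cU$ put $F=f^{n_0}$. The restriction of $F$ to a fixed neighborhood of $H_e$ extends to a diffeomorphism $F_e$ of $\R^3$, depending continuously on $f$, at uniform $C^1$ distance less than $\kappa^4$ from the affine branch. Since $F$ is a first return map, its perturbations near the strips are realized by perturbations of $f$.

For $\om\in\cA^\Z$ and $k\geq0$ write $F_\om^k=F_{\om_{k-1}}\circ\dots\circ F_{\om_0}$ and $F_\om^{-k}=F^{-1}_{\om_{-k}}\circ\dots\circ F^{-1}_{\om_{-1}}$. Define the {\it slabs}
$$C^+_j(\om)=\{z:|y(F^j_\om z)|\le1\},\qquad C^-_j(\om)=\{z:|x(F^{-j}_\om z)|\le1\}.$$
They decrease with $j$, and slabs of the same kind given by different words of length $j$ are disjoint.

The following facts are standard \cite{HPS}. The set $W^{cs}(\om)=\bigcap_jC_j^+(\om)$ is a graph over the $(x,t)$-plane. It is foliated by strong stable leaves $\ell^s(z)$, which are graphs over the $x$-axis, and these objects depend only on the future of $\om$. Symmetrically, $W^{cu}(\om)=\bigcap_jC^-_j(\om)$ is foliated by strong unstable leaves $\ell^u(z)$. The {\it center curve} $\gamma(\om)=W^{cs}(\om)\cap W^{cu}(\om)$ is a graph over the $t$-axis, which we order by $t$. It meets each of these leaves once. All these graphs have slope $O(\kappa^4)$, form invariant families, and vary continuously with $\om$ and $f$, together with their tangent spaces. There is $c_0>0$ such that
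\begin{equation}\label{sep}
d(\gamma(\om),\gamma(\om'))\ge c_0L_0^{-j}\quad\text{if $\om$ and $\om'$ differ somewhere in }[-j,j].
\end{equation}

Finally, fix $\eps_0>0$ with the following properties for all $f\in\cU$. Within distance $\eps_0$ of $C_1^+(\om)\cap\{|x|\le1,|t|\le3/4\}$ one has $F=F_{\om_0}$. The slab $C_1^+(\om)$ is at distance more than $2\eps_0$ from $\{|y|=1\}$. The symmetric statements hold for $F^{-1}$.

Given a set of words $\cW\subset\cA^n$, we write $\Sigma=\cW^\Z$ and denote its shift by $\sigma$. By concatenation, elements of $\Sigma$ are also regarded as elements of $\cA^\Z$. For them, indices refer to letters of $\cW$. A {\it section} over $\cW$ is a continuous map $a:\Sigma\to\R^3$ such that $a(\om)\in\gamma(\om)$, $F^n_\om(a(\om))=a(\sigma\om)$, and all the points $F^k_\om(a(\om))$ satisfy $|t|<1/2$. These points then form true orbits of $F$.

\begin{definition}
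A {\it flat horseshoe} over $\cW$ is the image $\Lambda$ of a section such that:
\begin{itemize}
\item[-] $F^i(\Lambda)\cap\Lambda=\emptyset$ for $0<i<n$;
\item[-] in suitable affine coordinates, again denoted $(x,t,y)$, one has $\Lambda\subset\{t=0\}$, and near each point of $\Lambda$ the map $F^n$ is affine, diagonal and preserves $t$.
\end{itemize}
\end{definition}

\begin{proposition}\label{flat}
Let $\cV\subset\cU$ be open and non empty. For every large $n$, some $f\in\cV$ has a flat horseshoe over a set $\cW\subset\cA^n$ with $\#\cW\ge e^{\kappa^3n/2}$.
\end{proposition}

It is essential that the rate $\kappa^3/2$ does not depend on $\cV$.

\begin{proof}
Take a smooth $f\in\cV$. The map $F_0$ has a fixed point $p$ with $t(p)=O(\kappa^2)$ and center eigenvalue $\lambda_c=\exp(-\kappa^2+O(\kappa^4))$. By (P2) we may assume that $F$ is affine in a ball $V$ around $p$.

\smallskip
{\it Step 1: many almost homoclinic orbits.} Call a strong stable leaf {\it low} if $|t|\le2\kappa$ on its part with $|x|\le1$. The leaf $\ell^s(p)$ is low. If $\ell$ is low and $e'$ is given, then $F^{-1}_{(e',e'')}(\ell)$ is low when $e''$ is the sign of $t$ at some point of that part of $\ell$. Working backwards, we can thus realize any finite sequence of signs by a word along which all preimages of $\ell^s(p)$ are low. Adding a sign on the left only adds a letter on the left.

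Put $j=\lfloor\kappa^3n\rfloor$. A {\it code} is a sequence $c$ of $j$ signs beginning with $+$. For an integer $s\in[\kappa n,3\kappa n]$, realize in this way the sequence
$$(-)^s\;c\;(+)^{\lfloor3\kappa n\rfloor},$$
and call the resulting word an {\it excursion}. Surround it by zeros to get $\om\in\cA^\Z$, with the origin at the beginning of the code. Let $z^+,z^-\in\gamma(\om)$ be the points whose forward, respectively backward, orbits fall on $\ell^s(p)$, respectively $\ell^u(p)$. At time $-s$ both orbits satisfy $|t|\le2\kappa$. The center arc between them is then contracted $s$ times by a factor at most $e^{-\kappa/2}$. Hence
\begin{equation}\label{gap}
|z^+-z^-|\le e^{-\kappa^2n/2}.
\end{equation}

Consider the pseudo-orbit made of the past of $z^-$ and the future of $z^+$. It stays in $\{|t|\leq10\kappa\}$. Let $l$ be the length of the excursion, and let $\Theta(s)$ be $(n-l)\log\lambda_c$ plus the logarithm of the product of the center derivatives along the excursion. Then
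$$\Theta(s)=\kappa(3\kappa n-s)-\kappa^2n+O(\kappa^3n),$$
so $\Theta$ changes sign in $[\kappa n,3\kappa n]$. The pseudo-orbits for $s$ and $s+1$ have the same letters from time $-s$ on, and approach each other uniformly as time passes. By uniform continuity of the center direction, $\Theta(s+1)-\Theta(s)=o(n)$. For each code we fix $s$ with $\Theta(s)=o(n)$, uniformly in the code.

\smallskip
{\it Step 2: closing the gaps.} In any of these $2^{j-1}$ sequences, $j$ minus signs are followed by a plus sign only at the beginning of the code. By \eqref{sep}, each $z^-$ is thus at distance at least $c_0L_0^{-j}$ from the points of all the pseudo-orbits at other times or with other codes. Apply (P1) in the ball of radius $c_0L_0^{-j}/10$ around $z^-$, to move $z^-$ to $z^+$ before applying $F$. By \eqref{gap}, and since $\kappa\log L_0<1/2$, the size of this perturbation tends to zero as $n\to\infty$. Each code now gives an orbit $(z_k)$ going from $\ell^u(p)$ to $\ell^s(p)$.

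\smallskip
{\it Step 3: linearization.} Take affine coordinates centered at $p$ which diagonalize $F|V$. Let $k_-$ be the time $q$ steps before the excursion, and $k_+$ the time $q$ steps after it. Here $q$ is large and independent of $n$. Then $z_k$ lies in $V$ on the $y$-axis for $k\le k_-$, and on the $x$-axis for $k\ge k_+$. At $z_{k_\pm}$ the three invariant directions are as close as we wish to the coordinate directions.

Use the coordinate frame at $z_{k_\pm}$, and unit vectors in the invariant directions at the intermediate points. There are linear maps $A_k$ close to $DF(z_k)$, for $k_-\le k<k_+$, which are diagonal in these frames. Since $k_+-k_-\ge\kappa n$ and $\Theta(s)=o(n)$, a further change of size $o(1)$ makes the product of their center entries equal to $\lambda_c^{-(n-k_++k_-)}$. Determinants are restored with the stable entries.

Put $\rho=L_0^{-8\kappa n}$. A window of radius $7\kappa n$ around a time in $[k_-,k_+]$ contains the whole excursion, so it determines the code and the time. By \eqref{sep}, the balls $B(z_k,2\rho)$, for all codes and $k_-\le k<k_+$, are disjoint and contain no other point of these orbits. On them the perturbation of Step 2 is a translation or the identity. By (P2) we make $F$ affine with linear part $A_k$ on $B(z_k,\rho/2)$. For large $q$ and $n$ we remain in $\cV$.

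\smallskip
{\it Step 4: the horseshoe.} For each code compose $\lfloor n/2\rfloor$ iterates of $DF(p)$, the $k_+-k_-$ affine maps just obtained, and further iterates of $DF(p)$ up to a total of $n$ maps. The result is
$$(x,t,y)\mapsto(\lambda x+x',\;t,\;\mu(y-y')),\qquad |\lambda|,\,|\mu|^{-1},\,|x'|,\,|y'|\le e^{-\chi_0n/4}.$$
Each bi-infinite sequence of codes has a unique bounded orbit in $\{t=0\}$ under these maps. During each block of $n$ steps it follows the corresponding orbit $(z_k)$ at distance $O(e^{-\chi_0n/4})$, which is much less than $\rho$. So it is an orbit of $F$, and $F^n$ is given near it by the above formula.

We obtain a section over $2^{j-1}\geq e^{\kappa^3n/2}$ different words of length $n$. All excursions begin at the same time modulo $n$, whence $F^i(\Lambda)\cap\Lambda=\emptyset$ for $0<i<n$.
\end{proof}

\section{Robustness of stacked horseshoes}

A section is {\it attracting} (resp. {\it repelling}) if its image is a hyperbolic set of $F^n$ with contracted (resp. expanded) center direction. We write $a<b$ if $a(\om)<b(\om)$ for every $\om$. The local unstable manifolds of an attracting section $a$ lie in strong unstable leaves. Hence $a(\om')\in\ell^u(a(\om))$ whenever $\om$ and $\om'$ have the same past. The symmetric fact holds for repelling sections.

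Let $w\ne v$ be words of the same length $|w|$ in the alphabet $\cW$. Put
$$\om^0=w^\infty.\,w^\infty,\qquad\om^1=w^\infty.\,v\,w^\infty,\qquad\om^2=w^\infty.\,vv\,w^\infty .$$
These sequences lie in different orbits of $\sigma$, since they differ from $\om^0$ in different finite numbers of places.

\begin{definition}
A {\it $(w,v)$-weave} is a list $\alpha_1<\beta_1<\alpha_2<\dots<\beta_6<\alpha_7$ of hyperbolic fixed points of $F^{n|w|}$ in $\gamma(\om^0)$, with center direction contracted at the $\alpha_i$ and expanded at the $\beta_i$, which satisfies the following. For $\tau=1,2$, let $\alpha_i^\tau$ be the point of $\gamma(\om^\tau)$ on $\ell^u(\alpha_i)$, and let $\beta_i^\tau$ be the point of $\gamma(\om^\tau)$ sent to $\ell^s(\beta_i)$ by $F^{\tau n|w|}$. Then
\begin{equation}\label{weave}
\beta_1^\tau<\alpha_i^\tau<\beta_2^\tau\ \text{ for } i\le\tau+2,\qquad
\beta_5^\tau<\alpha_i^\tau<\beta_6^\tau\ \text{ for } i\ge\tau+3.
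\end{equation}

An {\it $N$-stack} over $\cW$ is a list of sections $a_1<b_1<\dots<a_N<b_N$, with $a_i$ attracting and $b_i$ repelling, with the following property. For every $i$, and all $w\neq v$ of the same length at most $N$, the arc between $a_i(\om^0)$ and $b_i(\om^0)$ contains $N$ $(w,v)$-weaves spanning disjoint arcs in its interior.
\end{definition}

\begin{proposition}\label{stack}
If $f\in\cU$ has a flat horseshoe over $\cW$, then for every $N$ each neighborhood of $f$ contains a non empty open set of diffeomorphisms with an $N$-stack over $\cW$.
\end{proposition}

\begin{proof}
Having an $N$-stack is an open condition, because hyperbolic sets persist and strong leaves vary continuously. So one small perturbation suffices.

We use the coordinates of the flat horseshoe $\Lambda$. Let $\widehat\Lambda$ be the union of the segments $|t|\le\theta_0$ parallel to the $t$-axis through the points of $\Lambda$. For small $\theta_0$ these segments lie in the center curves. We shall precompose $f$ with diffeomorphisms supported near $\widehat\Lambda$. Near $\widehat\Lambda$, this precomposes $F^n$ with the same diffeomorphisms. For a function $H$ we write $X_H=(-\partial_tH,\partial_xH,0)$, which is divergence free.

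Fix numbers $\alpha_1<\beta_1<\dots<\alpha_7$ in $(-1,1)$. For $\tau=1,2$ choose a smooth vector field $\psi_\tau$ supported in $(-1,1)$ whose time one map sends $\alpha_i$ into $(\beta_1,\beta_2)$ for $i\le\tau+2$, and into $(\beta_5,\beta_6)$ otherwise. Let $\varphi(x,y)$ be a bump function equal to $1$ near $0$, and let $\Phi_\tau$ be the time $1/q$ map of $X_{\varphi x\psi_\tau(t)}$. It preserves the $t$-axis and acts on it by the flow of $\psi_\tau$. It is $O(1/q)$-close to the identity in the $C^1$ topology, and so are its conjugates by contracting homotheties.

Choose $2N$ heights in $(-\theta_0,\theta_0)$ for the sections. Between them choose a different height $t_0$ for each of the finitely many required weaves. For a $(w,v)$-weave and $\tau=1,2$, take $q$ points $(x_0,0,y_0)$ of the orbit in $\Lambda$ with itinerary $\om^\tau$. At each $(x_0,t_0,y_0)$ place a copy of $\Phi_\tau$ scaled by a factor $\theta$. The chosen points are isolated in the union of the three orbits given by $\om^0,\om^1,\om^2$, which is compact. So, for small $\theta$, the supports are disjoint and avoid the center segments through all other points of these three orbits. Moreover, the layers $|t-t_0|\le\theta$ are disjoint and avoid the $2N$ heights. After this perturbation, an orbit in such a layer over $\om^0$ keeps its height. An orbit over $\om^\tau$ undergoes in total the rescaled time one map of $\psi_\tau$. Thus \eqref{weave} holds for the rescaled points $\alpha_i,\beta_i$, which are not yet hyperbolic.

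Finally choose a smooth $\psi(t)$ with simple zeros at the $2N$ heights and at all the rescaled points. We ask that $\psi'<0$ at those intended to be attracting, and $\psi'>0$ at the others. Compose with the flow of $X_H$ for a very short time, where $H$ is supported near $\widehat\Lambda$ and equals $x\psi(t)$ in a neighborhood of it. The center curves move very little. On them, outside the previous supports, $t$ evolves exactly by the flow of $\psi$. So the $2N$ heights give the required sections, and the rescaled points give hyperbolic fixed points of the required types. The strict inequalities \eqref{weave} persist.
\end{proof}

\section{Strong leaves in a smooth model}

Give $M$ a Riemannian metric which is Euclidean near the flat box, and embed $M$ isometrically in some $\R^d$. Let $r\ge3$. A $C^r$ immersion $c:[0,1]\to M$ is {\it regular} if $|c^{(k)}|\le|c'|$ everywhere, for $2\le k\le r$. Restrictions to subintervals are always reparametrized affinely by $[0,1]$, which preserves regularity.

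An arc is {\it tame} if it is the image of a $C^{1,1}$ immersion of $[0,1]$ with $|c''|\le|c'|$ almost everywhere. Its speed then varies by a factor at most $e$, and its direction by at most one radian. So it is embedded, and its length is at most twice its diameter. Subarcs of tame arcs are tame. A sequence of tame arcs has a subsequence converging either to a point or, in the $C^1$ topology, to a tame arc.

\begin{lemma}\label{reparam}
There is $C_r$ with the following property. Let $H$ be a $C^r$ diffeomorphism of $M$ such that $H^{\pm1}$ are $K$-Lipschitz, $K\ge2$. If $c$ is regular and its diameter is small in terms of $r$, $K$ and a bound for $\|H\|_{C^r}$, then $H\circ c$ can be cut into at most $C_rK^{2/(r-1)}\log K$ regular pieces.
\end{lemma}

\begin{proof}
Extend $H$ near $M$ by the nearest point projection. Put $s=|c'(0)|$, which is small, and $v=(H\circ c)'$. By the chain rule,
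$$s/(eK)\le|v|\le eKs,\qquad |v^{(r-1)}|\le eKs+O(s^2)\le3Ks.$$
Cut $[0,1]$ into $\lceil(100K^2)^{1/(r-1)}\rceil$ equal intervals. On each of them $v$ differs from a Taylor polynomial $P$ of degree $r-2$ by at most $\min|v|/10$. The function $|P|$ meets $O(\log K)$ dyadic ranges, and $|P|^2$ is a polynomial. So $O(r\log K)$ further cuts give intervals $J$ on which
$$\max_J|v|\le3\min_J|v|,\qquad |J|^{r-1}\max_J|v^{(r-1)}|\le\min_J|v|.$$
By interpolation, $|J|^k\max_J|v^{(k)}|\le C'_r\min_J|v|$ for $1\le k\le r-1$. Cut each $J$ into $\lceil C'_r\rceil$ equal parts.
\end{proof}

Given an integer $L\ge2$, fix $r\geq 3$ with $L^{2/(r-1)}<e^{\kappa^3/8}$, and then $k_*$ with
$$C_rL^{2k_*/(r-1)}\log L^{k_*}\le e^{\kappa^3k_*/4}.$$
Given also $D$, consider the diffeomorphisms $G$ such that $G^{\pm1}$ are $L$-Lipschitz and $\|G^{\pm1}\|_{C^r}\le D$. Choose $\eps_1\le1/2$ so that Lemma \ref{reparam} applies to all the maps $G^{\pm k_*}$, with $K=L^{k_*}$, and to curves of diameter at most $\eps_1$.

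We say that $f\in\cU$ has a {\it model of type $(L,D,D')$} if $h\circ F=G\circ h$ for such a $G$ and a homeomorphism $h$ satisfying
$$d(z,z')\le1/D'\Rightarrow d(hz,hz')\le\eps_1,\qquad d(hz,hz')\le1/D'\Rightarrow d(z,z')\le\eps_0.$$
Here $D,D'$ are integers and $1/D'$ is less than the injectivity radius. Every $f\in\cU$ with a smooth model has a model of one of these countably many types.

Fix a type. Call $n$ {\it admissible} if it is a multiple of $k_*$, if $B:=e^{\kappa^3n/4}\ge2$, and if strong unstable leaves meet the slabs $C_n^+$, and strong stable leaves meet the slabs $C_n^-$, in arcs shorter than $1/(3D')$. All large multiples of $k_*$ are admissible. Fix an admissible $n$ and $\cW\subset\cA^n$ with
$$Q:=\#\cW\ge B^2\geq 2B.$$
Let $\PP$ be the uniform Bernoulli measure on $\Sigma$.

In the rest of this section $f$ has a model of the given type, and $T=G^n$. For an attracting section $a$, a repelling section $b$ and $j\ge1$, define the arcs
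$$I_j(a,\om)=h\big(\ell^u(a(\om))\cap C^+_{jn}(\om)\big),\qquad J_j(b,\om)=h\big(\ell^s(b(\om))\cap C^-_{jn}(\om)\big).$$
The first depends only on $(\om_k)_{k<j}$, and the second on $(\om_k)_{k\ge-j}$. Moreover
\begin{equation}\label{inv}
T^{-1}I_j(a,\om)=I_{j+1}(a,\sigma^{-1}\om),\qquad TJ_j(b,\om)=J_{j+1}(b,\sigma\om).
\end{equation}
Each statement below has a counterpart obtained by reversing time, which we use freely. No constant depends on $f$, $h$, $G$ or the sections. Put $\delta_j=L^{-jn}/D'$.

\begin{lemma}\label{itin}
Let $a$ be an attracting section.
\begin{itemize}
\item[(a)] If $h(z)$ is $\delta_j$-close to $I_1(a,\om)$, then $z\in C^-_{jn}(\om)$.
\item[(b)] If $h(z)$ is $\delta_j$-close to an endpoint of $I_j(a,\om)$, and $\om'$ agrees with $\om$ on $[0,j)$, then $z\notin C^+_{jn+1}(\om')$. The two endpoints give points on opposite sides of this slab.
\item[(c)] If the whole $T$-orbit of $h(z)$ is $\delta_1$-close to that of $h(a(\om))$, then $z\in\gamma(\om)$.
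\end{itemize}
\end{lemma}

\begin{proof}
If $d(hz,hz')\le\delta_j$, the $F$-orbits of $z$ and $z'$ stay $\eps_0$-close for $jn$ steps in both directions. By the choice of $\eps_0$, in each case $z$ follows the branches prescribed by $\om$ during the relevant time. In (a) we get $|x(F_\om^{-jn}z)|\le1$. In (b), $y(F_\om^{jn}z)$ is $\eps_0$-close to $1$ or to $-1$, according to the endpoint. In (c), $z$ lies in all the slabs of $\om$.
\end{proof}

In particular, the endpoints of $I_j(a,\om)$ are at distance at least $\delta_j$ from $h(a(\om))$.

\begin{proposition}\label{tame}
For every attracting section $a$ and $j\geq1$,
$$\int\operatorname{length}I_j(a,\om)\,d\PP\le Q^{2-j},\qquad \PP\{I_j(a,\om)\text{ is not tame}\}\le2Q^{2-j}.$$
\end{proposition}

\begin{proof}
Say that a path {\it crosses} a slab if its image by $h^{-1}$ lies in the slab and joins its two boundary components. For each $e\in\cW$ choose $\om^e$ with $\om^e_0=e$. Choose a smooth immersed path $c_e$ which crosses $C_n^+(\om^e)$ and is $C^0$-close to $I_1(a,\om^e)$.

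Suppose that $c_{e_0\dots e_{s-1}}$ is defined and crosses the slab of $e_{s-1}$. It has $Q$ subpaths, on disjoint parameter intervals, crossing the slabs of the words $e_{s-1}e_s$, $e_s\in\cW$. Define $c_{e_0\dots e_s}$ as their images by $T$.

We first note that
\begin{equation}\label{conv}
c_{\om_{-s}\dots\om_0}\to I_1(a,\om)\quad\text{in the Hausdorff distance as }s\to\infty.
\end{equation}
Indeed, let $e=\om_{-s}$, and let $\om'$ have the past of $\om^e$ and the future of $\sigma^{-s}\om$. A point of the path is $T^sh(z)$, with $h(z)\in c_e$ and $z\in C^+_{(s+1)n}(\om')$. The line through $z$ parallel to the $y$-axis meets $W^{cs}(\om')$ at a point $z'$ close to $a(\om')$. As $a$ is attracting, the orbit of $z'$ stays close to that of $a(\om')$ and converges to it, uniformly in $\om'$. The iterates of the line through the orbit of $z'$ thus converge to the strong unstable leaves of the section. This gives \eqref{conv}, since the paths cross the whole slab and $a$ is continuous.

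The same argument shows the following, if the $c_e$ are close enough to their arcs. All the subpaths above, and their first $n$ images by $G$, are sent by $h^{-1}$ to sets of diameter at most $1/D'$. So they have diameter at most $\eps_1$.

Let $\nu(c)<\infty$ be the least number of regular pieces into which a path $c$ can be cut. The values of $\nu$ on $Q$ disjoint subpaths of $c$ add up to at most $\nu(c)+Q$. By Lemma \ref{reparam}, applied $n/k_*$ times, taking the image of one of our subpaths by $T$ multiplies $\nu$ by at most $B$. So the mean $\bar\nu_s$ of $\nu(c_{e_0\dots e_s})$ over all words satisfies
$$\bar\nu_s\le B(\bar\nu_{s-1}/Q+1)\le\bar\nu_{s-1}/2+B.$$
By Fatou's lemma, $\nu(\om)=\liminf_s\nu(c_{\om_{-s}\dots\om_0})$ has integral at most $2B\le Q$.

By \eqref{conv} and compactness, $I_1(a,\om)$ is a union of at most $\nu(\om)$ tame arcs or points, each of length at most $1$. Now fix $(\om_k)_{k\le0}$. The $Q^{j-1}$ equally likely arcs $I_j(a,\om)$ are disjoint subarcs of $I_1(a,\om)$. Their total length is at most $\nu(\om)$. At most $2\nu(\om)$ of them contain an endpoint of a piece, and each of the others lies in a single piece. Integrating gives both estimates.
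\end{proof}

Orient the arcs $I_j$ by $y$ and the arcs $J_j$ by $x$. Let $\Delta$ be the Fr\'echet distance between oriented arcs, that is, the infimum of the uniform distances between their increasing parametrizations. The arcs of length at most a given number form a totally bounded set for $\Delta$. The next lemma expresses the linking of strong leaves.

\begin{lemma}\label{gate}
Let $b<a<b'$ be sections, with $a$ attracting and $b,b'$ repelling. Suppose that
$$\Delta\big(J_j(b,\om),J_j(b',\om)\big)<\eta\le\min(\delta_j,\delta_l).$$
Then, for every $\om'$ agreeing with $\om$ on $[-j,\infty)$, the arc $I_l(a,\om')$ has a point within distance $\eta$ of $J_j(b,\om)$.
\end{lemma}

\begin{proof}
Join corresponding points of the two arcs by short geodesics, and apply $h^{-1}$. This gives a continuous map of a square into the chart, which we call the ribbon. Two of its sides run along $\ell^s(b(\om))$ and $\ell^s(b'(\om))$. We call the other two its ends.

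Write $W^{cu}(\om')$ as $x=\phi(t,y)$, and let $t=\theta(y)$ along $\ell^u(a(\om'))$. This leaf is the zero set of
$$(P_1,P_2)=(x-\phi(t,y),\;t-\theta(y)).$$
By Lemma \ref{itin}(b), with time reversed, $P_1$ is positive on one end and negative on the other. On each of the remaining sides it vanishes exactly once, at $b(\om')$ and at $b'(\om')$ respectively. These points lie on $\gamma(\om')$, below and above $a(\om')$. All slopes being small, $P_2$ is negative at the first and positive at the second.

Hence $(P_1,P_2)$ has winding number $\pm1$ on the boundary of the square, and the ribbon meets $\ell^u(a(\om'))$. By Lemma \ref{itin}(a), with time reversed, the ribbon lies in $C^+_{ln}(\om)=C^+_{ln}(\om')$.
\end{proof}

\section{Non existence of smooth models}

We now prove the obstruction, and then deduce the results of the introduction.

\begin{proposition}\label{obstruction}
Fix a type $(L,D,D')$, an admissible $n$, and $\cW\subset\cA^n$ with $\#\cW\ge e^{\kappa^3n/2}$. There is $N$ such that no $f\in\cU$ with an $N$-stack over $\cW$ has a model of this type.
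\end{proposition}

\begin{proof}
Suppose that for each $N$ there is such an $f_N$, with model $(h_N,G_N)$. Along a subsequence, $T_N=G_N^n$ converges in the $C^2$ topology to a diffeomorphism $T$. The maps $h_N$ need not converge. From now on sections, weaves and center curves are carried to the model by $h_N$ without change of notation.

\smallskip
{\it Step 1: a stationary limit.} Choose $\om$ with law $\PP$ and, independently, $i$ uniformly in $\{1,\dots,N-1\}$. Let $\eta_j(\om,i)$ be the least $\eta\le1$ for which both of the following hold, or $1$ if there is none:
\begin{itemize}
\item[-] for some $i'<i<i''$, the arcs $J_j(b_{i'},\om)$ and $J_j(b_{i''},\om)$ are within $\Delta$-distance $\eta$ of $J_j(b_i,\om)$;
\item[-] for some $i'<i+1<i''$, the arcs $I_j(a_{i'},\om)$ and $I_j(a_{i''},\om)$ are within $\Delta$-distance $\eta$ of $I_j(a_{i+1},\om)$.
\end{itemize}
For each $j$ we have $\eta_j\to0$ in probability as $N\to\infty$. To see this, divide all arcs of length at most $R$ into finitely many classes of $\Delta$-diameter at most $\eta$. For fixed $\om$, only boundedly many indices are the first or the last whose arc is in a given class. By Proposition \ref{tame}, an arc is longer than $R$ with probability at most $Q^{2-j}/R$.

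Both $a=a_i$ and $a=a_{i+1}$ lie between $b_{i'}$ and $b_{i''}$. When $\eta_j$ is small, Lemma \ref{gate} gives
$$d(a(\om),b_i(\om))\le\diam I_j(a,\om)+\diam J_j(b_i,\om)+3\eta_j.$$
Let $N\to\infty$ and then $j\to\infty$, and apply this also with $i+1$ in place of $i$. We find that the diameter of $\{a_i(\om),b_i(\om),a_{i+1}(\om),b_{i+1}(\om)\}$ tends to zero in probability.

Let $\xi_N(\om,i)$ be the following list: $\om$; these four points; and, for every $j$, the four arcs of level $j$ through them, four bits telling whether these arcs are tame, and $\eta_j$. We regard arcs as compact sets with the Hausdorff distance. Then $(\xi_N(\sigma^k\om,i))_{k\in\Z}$ is a stationary process with values in a compact metrizable space. Pass to a weak limit of its law. Denote by $I_j$ and $J_j$ any of the limit sets of the two kinds at time $0$. Almost surely:
\begin{itemize}
\item[(L1)] the four points at time $k$ are equal to one point $x_k$, and $T(x_k)=x_{k+1}$;
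\item[(L2)] all the $\eta_j$ vanish, and for large $j$ all the bits of level $j$ say ``tame'';
\item[(L3)] $I_j$ and $J_j$ contain $x_0$ and have diameter at least $\delta_j$, and there is a finite random variable $K$ such that, for $j\ge1$ and $k\ge0$,
$$\diam T^{-k}I_j\le K2^{-j-k},\qquad\diam T^kJ_j\le K2^{-j-k}.$$
\end{itemize}
Here we used \eqref{inv}, Proposition \ref{tame}, the Borel--Cantelli lemma, and the convergence of $\sum_{j,k}2^{j+k}Q^{2-j-k}$.

Replace the limit law by a typical ergodic component. These properties still hold, and $\om$ still has law $\PP$. Almost every realization lies in the support of the weak limit. So it is the limit, at every time, of the sequences given by some $(\om^N,i_N)$.

Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the Lyapunov exponents of $T$ for the law of $x_0$. The construction is symmetric under time reversal, and the weaves will be used only when $\lambda_2=0$. We may therefore assume that $\lambda_2\le0$.

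\smallskip
{\it Step 2: charts and two words.} Let $\eps>0$ be very small in terms of the exponents. We use Lyapunov charts \cite{KM}. These are maps $\Psi_x:B(0,q(x))\to M$ with $\Psi_x(0)=x$, where $\R^3$ carries the maximum of the norms of the Oseledets blocks. They have the following properties:
\begin{itemize}
\item[-] $q\le\delta_1/2$ and $q(T^{\pm1}x)\ge e^{-\eps}q(x)$;
\item[-] $\Psi_x$ is $1$-Lipschitz and $\Psi_x^{-1}$ is $q(x)^{-1}$-Lipschitz;
\item[-] in the charts, the derivative of $T$ is $\eps$-close to a block diagonal matrix whose blocks stretch vectors by factors in $[e^{\lambda_i-\eps},e^{\lambda_i+\eps}]$.
\end{itemize}

By (L3), for large $j$ the sets $T^{-k}I_j$ lie in the charts at $x_{-k}$, where their diameters are $O(2^{-k}e^{\eps k})$. As $I_j$ is not a point, $\lambda_1>0$. The sets $J_j$ show in the same way that $\lambda_3<0$.

Write vectors as $(\zeta,u)\in\R^2\times\R$, where $u$ corresponds to $\lambda_1$. Call a vector {\it vertical} if $|\zeta|\le|u|$, and a $C^1$ arc vertical if its tangent vectors are. Put $\chi=\min(\lambda_1,1)/2$. Any map whose derivative is $4\eps$-close to one of the above matrices has two properties.
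\begin{itemize}
\item[(V1)] It expands vertical chords and tangent vectors by at least $e^\chi$, and their images satisfy $|\zeta|\le e^{-\chi}|u|$.
\item[(V2)] If the image of a chord is not vertical, then the chord is not vertical, and it is expanded by at most $e^{10\eps}$.
\end{itemize}
By (V2) and the decay of the diameters, for large $j$ all chords of all the sets $T^{-k}I_j$ are vertical. By (V1), the chords of $I_j$ satisfy $|\zeta|\le e^{-\chi}|u|$.

Choose $q_0$ and $K_0$ so that $q(x_0)\ge2q_0$ and $K\le K_0$ with positive probability. Fix $j$ so large that, with positive probability, we have in addition this property of the chords and tame bits at level $j$. We also ask that
$$R:=10K_02^{-j}/q_0<q_0/10.$$
Inside this event choose an event $E$ of positive probability on which $\om_{[-j,j]}$ is a fixed word $\om^*_{[-j,j]}$, and $\Psi_{x_0}$ is very close to one of these charts, $\Psi_*$. We may then use $\Psi_*$ instead of $\Psi_{x_0}$ on $E$. This changes the derivatives by less than $\eps$. It leaves $x_0$ within $R/10$ of the origin, and the chords of $I_j$ in the cone $|\zeta|\le e^{-\chi/2}|u|$.

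Fix a typical realization and $(\om^N,i_N)$ converging to it, and write $i=i_N$. Let $l_0>2j+1$ be large in terms of the constants chosen so far. Select an increasing sequence of visits to $E$, with gaps at least $l_0$. The words of $\om$ between consecutive selected visits cannot all commute, since $\om$ is not eventually periodic. Choose two of them with $w_1w_2\ne w_2w_1$.

Each $w\in\{w_1,w_2\}$ comes with a piece of orbit, which we relabel $x_0,\dots,x_l$, where $l=|w|$. We use $\Psi_*$ at its two ends and the Lyapunov charts in between, restricted to the radii $q_k=q_0e^{-\eps\min(k,l-k)}$. Every bi-infinite concatenation of $w_1$ and $w_2$ thus determines a sequence of charts. Only finitely many charts are involved, so for large $N$ the map $T_N$ satisfies (V1) and (V2) in them.

\smallskip
{\it Step 3: trapping.}

\smallskip
{\bf Claim:} {\it For large $N$, for $a\in\{a_i,a_{i+1}\}$ and every concatenation $\om'$ of $w_1$ and $w_2$, the orbit of $a(\om')$ stays in the corresponding charts, within $q_k/10$ of their origins.}

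\smallskip
A {\it past} is a left infinite sequence $\pi$ ending with $\om^*_{[-j,0)}$. Let $I(\pi)$ be the arc $I_{j+1}(a,\cdot)$ determined by $\pi.\,\om^*_{[0,j]}$. Call $\pi$ {\it good} if, in the chart $\Psi_*$, this is a vertical $C^1$ arc contained in $B(0,R)$.

Let $k$ be a time at which $w_1$ or $w_2$ begins or ends in the realization. The arcs $I_j(a,\sigma^k\om^N)$ are tame for large $N$, and have diameter at least $\delta_j$. Their $C^1$ limits have chords in the cone $|\zeta|\le e^{-\chi/2}|u|$. So these arcs are vertical for large $N$. By (L3) they lie in $B(0,R)$. In particular a good past exists.

Let $\pi$ be good and $w\in\{w_1,w_2\}$. We show that $\pi w$ is good. Below, $o(1)$ refers to $N\to\infty$ and is uniform in $\pi$. Shift $\om^N$ so that $w$ begins at time $0$. Let $\om'$ have past $\pi$ and the future of $\om^N$, and put
$$\Gamma=I_{l+j+1}(a,\om')\subset I(\pi),\qquad\text{so that}\quad T_N^l\Gamma=I(\pi w).$$
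Since $\eta_j(\om^N,i)\to0$, Lemma \ref{gate} gives a point $z\in\Gamma$ at distance $o(1)$ from $J_j(b_i,\om^N)$. By (L3), its iterates $z_k=T_N^kz$ satisfy, in the charts,
\begin{equation}\label{shadow}
\|z_k-x_k\|\le(R/10)e^{-\chi k}+o(1),\qquad0\le k\le l.
\end{equation}

Let $\Gamma'$ be the largest subarc of $\Gamma$ containing $z$ whose first $l$ iterates stay in the charts and whose last iterate lies in $\{|u-u(z_l)|\le R/2\}$. By (V1), $T^k_N\Gamma'$ is vertical and lies within $(R/2)e^{-\chi(l-k)}$ of $z_k$. Hence
\begin{equation}\label{inside}
T_N^k\Gamma'\subset B\big(0,Re^{-\chi\min(k,l-k)}\big)\subset B(0,q_k/10).
\end{equation}

Suppose that $\Gamma'\ne\Gamma$. By \eqref{inside}, $T_N^l\Gamma'$ must then reach $|u-u(z_l)|=R/2$. The vertical arc $I_j(a,\sigma^l\om^N)$ lies within $R/10+o(1)$ of $x_l$. Its endpoints are on both sides of $a(\sigma^l\om^N)=x_l+o(1)$, at distance at least $\delta_j$. By \eqref{shadow}, $\|z_l-x_l\|<\delta_j/2$ if $l_0$ is large. So one of these endpoints, say $p$, has the same coordinate $u$ as some $p'\in T_N^l\Gamma'$.

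By (L3), $\|T_N^{-k}p-x_{l-k}\|\le(R/10)e^{-\chi k}+o(1)$ for $0\leq k\leq l$. The chord from $p$ to $p'$ is zero or not vertical. Applying (V2) back to time $\lfloor l/2\rfloor$ and using \eqref{inside}, we get
$$\|p-p'\|\le2R\,e^{10\eps l}e^{-\chi\lfloor l/2\rfloor}<\delta_j,$$
again if $l_0$ is large. But $p'\in I_{j+1}(a,\sigma^l\om')$, which contradicts Lemma \ref{itin}(b).

Therefore $\Gamma'=\Gamma$, and $\pi w$ is good. By induction and \eqref{inside}, the Claim holds for the forward orbit whenever $\om'$ is a good past followed by a concatenation. Every bi-infinite concatenation is a limit of shifts of such sequences, and $a$ is continuous. This proves the Claim.

\smallskip
{\it Step 4: the contradiction.} Using cut-off functions, extend the expressions of $T_N$ in our finitely many charts from the balls $B(0,q_k/2)$ to diffeomorphisms of $\R^3$. Their derivatives are $O(\eps)$-close to the block diagonal matrices, and their second derivatives are bounded independently of $N$. By the Claim, each concatenation $\om'$ has two different bounded orbits under these maps, those of $a_i(\om')$ and $a_{i+1}(\om')$. If $\lambda_2<0$ the sequence of maps is uniformly hyperbolic, and this is impossible.

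So $\lambda_1>\lambda_2=0>\lambda_3$, and the sequence of extended maps is partially hyperbolic. It has an invariant center curve $\widehat\gamma(\om')$, which is a graph of small slope over the middle axis and contains all points with bounded orbit. The arc of $\widehat\gamma(\om')$ between $a_i(\om')$ and $a_{i+1}(\om')$ stays at all times in the balls $B(0,q_k/2)$. Its points thus follow true orbits of $T_N$. By Lemma \ref{itin}(c), it is the arc of $\gamma(\om')$ between the two sections.

Take $w=w_1w_2$ and $v=w_2w_1$, and let $\om^0,\om^1,\om^2$ be as in Section 3. For $\tau=1,2$ define a homeomorphism $S_\tau$ of $\widehat\gamma(\om^0)$ by means of the extended maps. First slide along their strong unstable leaves to $\widehat\gamma(\om^\tau)$, then iterate $\tau|w|$ times, and then slide along their strong stable leaves back to $\widehat\gamma(\om^0)$.

The maps are $C^2$ and the center is one-dimensional, so these holonomies are $C^1$ diffeomorphisms \cite{PSW}. The logarithm of the derivative of a holonomy is the sum, over $k$, of the differences of the logarithms of the center derivatives at the $k$-th points of the two asymptotic orbits. On bounded sets the $k$-th term is exponentially small. It is also a H\"older function of the initial point, with a constant at most exponential in $k$. All these bounds are independent of $N$. Hence, with respect to arc length, $\log|S_\tau'|$ has a modulus of continuity independent of $N$ on the arc between $a_i(\om^0)$ and $a_{i+1}(\om^0)$.

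This arc has bounded length and contains $N$ disjoint $(w,v)$-weaves. Choose one spanning an arc of length $O(1/N)$. Then
\begin{equation}\label{dist}
\max_{[\alpha_1,\alpha_7]}|S_\tau'|\le(1+o(1))\min_{[\alpha_1,\alpha_7]}|S_\tau'|.
\end{equation}

The point of $\widehat\gamma(\om^\tau)$ obtained by sliding $\alpha_k$ is backward asymptotic to $\alpha_k$. By continuity of the sections, its orbit is eventually between $a_i$ and $a_{i+1}$, and hence always. So it is a point of $\gamma(\om^\tau)$ whose true orbit is backward asymptotic to $\alpha_k$. This property is preserved by the conjugacy. For $f_N$ it characterizes $\alpha_k^\tau$, since the local unstable manifold of $\alpha_k$ lies in its strong unstable leaf. In the same way, the last two operations defining $S_\tau$ send $\beta_k^\tau$ to $\beta_k$.

Therefore \eqref{weave} gives
$$S_\tau([\alpha_1,\alpha_7])\subset[\alpha_1,\alpha_7],\qquad S_1([\alpha_3,\alpha_4])\supset[\alpha_3,\alpha_5],\qquad S_2([\alpha_4,\alpha_5])\supset[\alpha_3,\alpha_5].$$
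By the first inclusion and \eqref{dist}, $|S_1'|$ and $|S_2'|$ are at most $1+o(1)$ on $[\alpha_1,\alpha_7]$. By the other two, one of these maps at least doubles the length of an arc. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
By Lemma \ref{box}, the given neighborhood contains an open set $\cU$ as in Section 2. There are countably many types. So it suffices to show that, for each type, the set $\mathcal S$ of $f\in\cU$ having a model of that type is nowhere dense.

Let $\cV\subset\cU$ be open and non empty. By Proposition \ref{flat}, some $f\in\cV$ has a flat horseshoe over a set $\cW\subset\cA^n$, with $n$ admissible and $\#\cW\ge e^{\kappa^3n/2}$. Let $N$ be given by Proposition \ref{obstruction}. By Proposition \ref{stack}, $\cV$ contains a non empty open set of diffeomorphisms with an $N$-stack over $\cW$. This open set misses $\mathcal S$.
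\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmC}]
In either space, let $\mathcal O$ be the union of all open sets in which the diffeomorphisms with a smooth model are meager. By second countability they are meager in $\mathcal O$. They are also meager in $\overline{\mathcal O}$, since the boundary of an open set is nowhere dense. Let $\mathcal R$ be the complement of this meager subset of $\overline{\mathcal O}$.

By Proposition \ref{mainprop}, in $\diff^1(M)$ the set $\overline{\mathcal O}$ contains all limits of diffeomorphisms with heterodimensional cycles. This proves Theorem \ref{thmC}. In $\dm$ it contains all non Anosov diffeomorphisms. Finally, an Anosov diffeomorphism is structurally stable, so it is conjugate to any sufficiently close smooth diffeomorphism. This proves Theorem \ref{thmA}.
\end{proof}

\end{document}
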